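# On Magnetic Inhibition of Rayleigh–Taylor Instability in Bounded Domains: the Role of Convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Rayleigh–Taylor problem for an inhomogeneous incompressible viscous magnetohydrodynamic fluid without resistivity, in a smooth bounded three-dimensional domain with a no-slip wall. A uniform magnetic field is always tangent to such a wall somewhere. We show that the shape of the wall at these points governs nonlinear stability. In a uniformly convex domain, the critical field strength of the linear theory is the sharp nonlinear threshold for every direction of the field. Above it, all small smooth perturbations give global solutions, which converge to smooth equilibria faster than any power of time. In every non-convex domain there is an open set of directions for which this smooth stability fails, however strong the field is.

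## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain. An inhomogeneous incompressible viscous magnetohydrodynamic (MHD) fluid without resistivity, moving in $\Omega$ under gravity, obeys

$$
\begin{cases}
\rho_t+v\cdot\nabla\rho=0,\\
\rho(v_t+v\cdot\nabla v)+\nabla p-\mu\Delta v=\lambda M\cdot\nabla M-g\rho e_3,\\
M_t+v\cdot\nabla M=M\cdot\nabla v,\\
\operatorname{div}v=\operatorname{div}M=0,\\
v|_{\partial\Omega}=0,\qquad(\rho,v,M)|_{t=0}=(\rho^0,v^0,M^0).
\end{cases}\tag{1.1}
$$

Here $\rho$, $v$, $M$ and $p$ are the density, velocity, magnetic field and total pressure, and $\mu,\lambda>0$, $g\ge0$ are constants. An *equilibrium* is a steady solution with $v=0$.

Fix a smooth positive profile $\bar\rho(x_3)$ and a constant field $\bar M=m\omega$, where $m\ge0$ and $|\omega|=1$. They form an equilibrium with $\nabla\bar p=-g\bar\rho e_3$. Its stability problem is the magnetic Rayleigh–Taylor (MRT) problem.

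If $m=0$ and $g\bar\rho'>0$ somewhere, the equilibrium is Rayleigh–Taylor (RT) unstable. In bounded domains this was proved by Jiang–Jiang [10] for strong solutions and by Jiang–Zhao [15] for classical solutions. A field anchored in the wall opposes the instability [5, 13]. For the linearized problem in a bounded domain, Jiang–Jiang [11] found a critical strength, which in our notation is

$$
m_{\rm c}^2:=\max\Big\{0,\ \sup_{0\ne w\in H^1_\sigma(\Omega)}\frac{g\int\bar\rho'w_3^2\,dx}{\lambda\int|\omega\cdot\nabla w|^2dx}\Big\}.\tag{1.2}
$$

Nonlinear stability is known in flat geometries. For slabs crossed by the field, see Tan–Wang [19], Jiang–Jiang [12] and Wang [21]. For a two-dimensional slab with a parallel field see [14], and for the whole space without gravity see [1]. The proofs in [12, 19, 21] recover normal derivatives from derivatives along the field and along the wall. This is impossible where the field is tangent to the wall, and every smooth bounded domain has such points. We know of no published nonlinear stability theorem for a uniform field in a smooth bounded domain, even with constant density.

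A related question, going back to Parker [17], is whether a perturbed field relaxes to a smooth equilibrium or must form current sheets. Enciso–Peralta-Salas [7] proved topological obstructions to relaxation in toroidal domains. In solar physics, field lines that graze the boundary are a recognized source of current sheets [16, 20]. We answer both questions for small perturbations in uniformly convex domains, and we prove that grazing lines obstruct smooth relaxation, with no symmetry assumption.

### 1.1. Main results

We write $H^k_\sigma$ for the divergence-free fields in $H^k\cap H^1_0$, $L^2_\sigma$ for their closure in $L^2$, and $\mathbb P$ for the orthogonal projection onto $L^2_\sigma$. "Smooth" means $C^\infty$ up to the boundary. A *deformation* is a smooth volume-preserving diffeomorphism $\Phi$ of $\overline\Omega$ that fixes $\partial\Omega$ pointwise. It acts by
$$\Phi_*(\rho,M)=(\rho,\ M\cdot\nabla\Phi)\circ\Phi^{-1}.$$

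Regard a sequence $v_0=v^0,v_1,\dots$ as the time derivatives of $v$ at $t=0$. The transport equations in (1.1) then determine those of $\rho$ and $M$. Put

$$
\mathcal C_j:=\mathbb P\,\partial_t^j\big[\rho(v_t+v\cdot\nabla v)-\mu\Delta v-\lambda M\cdot\nabla M+g\rho e_3\big]_{t=0}.\tag{1.3}
$$

Smooth data with $\rho^0>0$ and $\operatorname{div}M^0=0$ are *compatible* if there are smooth $v_j\in H^1_\sigma$ with $\mathcal C_j=0$ for all $j$. This is necessary for a smooth solution to exist.

**Theorem 1.1.** *Let $\Omega$ be uniformly convex, that is, let the principal curvatures of $\partial\Omega$ be positive. Let $\omega$ be arbitrary.*

*(1) Suppose $m>m_{\rm c}$. For every $k$ and $\varepsilon>0$ there are $l$ and $\delta>0$ such that all compatible data with*
$$\|(\rho^0-\bar\rho,v^0,M^0-\bar M)\|_{C^l}\le\delta$$
*generate a unique global smooth solution of (1.1), and*
$$\sup_{t\ge0}\|(\rho-\bar\rho,v,M-\bar M)(t)\|_{C^k}\le\varepsilon.\tag{1.4}$$
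*There is a deformation $\Phi$, independent of $v^0$, such that $(\rho^\infty,M^\infty):=\Phi_*(\rho^0,M^0)$ is a smooth equilibrium and*
$$\|(\rho-\rho^\infty,v,M-M^\infty)(t)\|_{C^j}=O(t^{-j})\quad\text{for every }j.\tag{1.5}$$
*If a deformation that is $\delta$-close to the identity in $C^l$ carries $(\rho^0,M^0)$ to $(\bar\rho,\bar M)$, then the limit is $(\bar\rho,\bar M)$.*

*(2) Suppose $m<m_{\rm c}$. Then there is a classical solution on $(-\infty,0]$ that tends to $(\bar\rho,0,\bar M)$ exponentially in every $H^k$ as $t\to-\infty$, while $\rho-\bar\rho$, $(v_1,v_2)$ and $v_3$ have positive $L^1$-norms at $t=0$. Thus the equilibrium is unstable in the Hadamard sense. This part holds in every smooth bounded domain.*

The perturbations in (1) may change the boundary values of $\rho$ and $M$ and the end points of the field lines. Compatibility does not restrict these perturbations:

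**Proposition 1.1.** *Let $\Omega$ be any smooth bounded domain, and fix $l$ and $\delta>0$. Every $(\rho^0,M^0)$ with $\operatorname{div}M^0=0$ that is sufficiently close to $(\bar\rho,\bar M)$ in $C^\infty$ has a compatible velocity with $\|v^0\|_{C^l}\le\delta$.*

**Remark 1.1.** The divergence constraint in (1.2) can be dropped. Take $\varphi\in C_c^\infty(\Omega)$ and a unit vector $a\perp\omega,e_3$. Test with $h\operatorname{curl}(\varphi\sin(a\cdot x/h)\,e_3\times a)$ and let $h\to0$. In particular, if $\bar\rho'$ is a positive constant and $\Omega$ is convex, then $m_{\rm c}=(\ell/\pi)\sqrt{g\bar\rho'/\lambda}$, where $\ell$ is the length of the longest chord parallel to $\omega$.

We now outline the proof of (1). First, we map $\Omega$ to the unit ball so that the field lines become vertical. Second, we split the no-slip solenoidal fields according to polynomial degree. This splitting is orthogonal for both $\int|\nabla w|^2$ and $\int|\partial_3w|^2$. With variable coefficients, the viscous and magnetic forms remain almost diagonal, each relative to its own norm. This gives estimates of all orders that are unaffected by the tangency. Finally, we apply the Nash–Moser theorem.

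Invariant spaces of polynomials are classical for inertial waves in ellipsoids [2, 6], and that idea is our starting point. Here it is used for no-slip problems with arbitrary smooth coefficients.

### 1.2. Non-convex domains

Call $\omega$ a *grazing direction* if there is a segment parallel to $\omega$ with the following properties. Its end points are transversal intersections with $\partial\Omega$. Its interior lies in $\Omega$, except for one point $P\in\partial\Omega$ at which the normal curvature in the direction $\omega$ is nonzero.

For a closed ball $O\subset\Omega$, let $\mathcal D(O)$ be the Fréchet space of smooth divergence-free fields supported in $O$.

**Theorem 1.2.** *Let $\Omega$ be a smooth bounded non-convex domain of diameter $L$. Its grazing directions form a nonempty open set. Let $\omega$ be one of them, and let*
$$\lambda m^2>gL^2\|\bar\rho'\|_\infty.\tag{1.6}$$
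*Then there are a closed ball $O\subset\Omega$, a number $\varepsilon>0$, and a residual subset $\mathcal R$ of a neighbourhood of $0$ in $\mathcal D(O)$ with the following property. If $\rho^0=\bar\rho$ and $M^0-\bar M\in\mathcal R$, then, whatever $v^0$ is, no global smooth solution satisfies both*
$$
\limsup_{t\to\infty}\|(\rho-\bar\rho,M-\bar M)\|_{C^2}\le\varepsilon,\qquad
\limsup_{t\to\infty}\|(\rho,M)\|_{C^8}<\infty.\tag{1.7}
$$

Condition (1.6) implies $m>m_{\rm c}$. Nevertheless, Theorem 1.2 and Proposition 1.1 show that (1.4) fails for $k=8$.

We do not settle the case $m=m_{\rm c}$, convex walls with vanishing curvature, or global existence in non-convex domains. Section 2 proves Theorem 1.1 and Proposition 1.1, and Section 3 proves Theorem 1.2.

## 2. Proof of Theorem 1.1

In this section $B$ is the unit ball, $\|\cdot\|$ is the spatial $L^2$-norm, and $\langle n\rangle=n+1$. Repeated indices are summed, and "near" refers to the $C^\infty$ topology. We assume $m>m_{\rm c}$ in Sections 2.1–2.4.

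### 2.1. Transformed MRT problem

**Lemma 2.1.** *For $M^0$ near $\bar M$ there are a smooth orientation-preserving diffeomorphism $\Psi:\overline B\to\overline\Omega$ and a smooth $\beta>0$ such that $M^0\circ\Psi=\beta\,\partial_3\Psi$. As $M^0\to\bar M$, they converge in $C^\infty$ to the pair $(\bar\Psi,\bar\beta)$ associated with $\bar M$.*

*Proof.* We first treat $\bar M$, using coordinates $(x_{\rm h},x_3)$ whose third axis is $\omega$. Write $\Omega=\{F<0\}$, where $F$ is smooth and uniformly convex on $\mathbb R^3$. Let $z_0(x_{\rm h})$ and $F_0(x_{\rm h})$ be the minimum point and minimum value of $F(x_{\rm h},\cdot)$. Then $F=F_0+z^2$, where

$$
z=(x_3-z_0)\Big(\int_0^1(1-\theta)\,\partial_3^2F\big(x_{\rm h},z_0+\theta(x_3-z_0)\big)\,d\theta\Big)^{1/2},\qquad\partial_3z>0 .
$$

The function $F_0$ is uniformly convex, with minimum $-c_1<0$ at a point $x_*$. The Morse lemma, continued along a gradient-like flow, gives an orientation-preserving diffeomorphism $\chi$ of $\mathbb R^2$ with $F_0+c_1=|\chi|^2$. The map $c_1^{-1/2}(\chi,z)$ sends $\overline\Omega$ onto $\overline B$ and preserves the vertical direction. Its inverse is $\bar\Psi$.

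Now pull $M^0$ back by $\bar\Psi$ and divide it by its third component. Using a fixed extension operator, extend the result to a field near $e_3$ on $\mathbb R^3$ with third component $1$. Its integral curves starting from $\{y_3=0\}$ define a diffeomorphism $\Xi$, near the identity, which maps vertical lines to field lines.

Repeat the construction for $F=|\Xi|^2-1$ on $[-2,2]^3$, this time with

$$
\chi=\Big(\int_0^1(1-\theta)\nabla^2F_0\big(x_*+\theta(x_{\rm h}-x_*)\big)d\theta\Big)^{1/2}(x_{\rm h}-x_*).
$$

The resulting map tends to the identity as $M^0\to\bar M$. Composing its inverse with $\Xi$ and $\bar\Psi$ gives $\Psi$. ∎

Let $X_t=v(t,X)$, $X(0)=\Psi$, $q=p(t,X)$ and $A=\operatorname{cof}\nabla X$. Set

$$J=\det\nabla\Psi,\qquad r=J\,\rho^0\circ\Psi,\qquad\nu=\mu/J,\qquad\kappa=\lambda J\beta^2.$$

The transport equations give
$$\rho\circ X=\rho^0\circ\Psi,\qquad M\circ X=\beta\,\partial_3X,\tag{2.1}$$
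and $\operatorname{div}M^0=0$ means $\partial_3(J\beta)=0$. Therefore (1.1) becomes $\mathcal F(X,q)=0$ with $X|_{\partial B}=\Psi$, where

$$
\mathcal F(X,q):=\begin{pmatrix}rX_{tt}-\partial_j(\nu A_{kj}A_{kl}\partial_lX_t)-\partial_3(\kappa\partial_3X)+A\nabla q+gre_3\\ \det\nabla X-J\end{pmatrix}.\tag{2.2}
$$

This expression is polynomial in the coefficients, the unknowns and their derivatives. The *reference state* consists of the coefficients associated with $(\bar\rho,\bar M)$ and the pair $(X,q)=(\bar\Psi,\bar p\circ\bar\Psi)$.

### 2.2. Polynomial decomposition

Let $\mathcal P_n$ be the space of polynomials of degree at most $n$, with $\mathcal P_n=\{0\}$ for $n<0$. Let $Q_n$ be the $L^2(B)$-projection onto $\mathcal P_n\ominus\mathcal P_{n-1}$, and put
$$|f|_s^2=\sum_n\langle n\rangle^{2s}\|Q_nf\|^2.$$

We use Markov's inequality $\|\nabla P\|_\infty\le Cn^2\|P\|_\infty$ for $P\in\mathcal P_n$, its consequence $\|P\|_\infty\le C\langle n\rangle^3\|P\|$, and Jackson's inequality
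$$\operatorname{dist}_{L^2}(f,\mathcal P_n)\le C_k\langle n\rangle^{-k}\|f\|_{H^k}.$$
They show that the norms $|\cdot|_s$ define the usual topology of $\mathcal E:=C^\infty(\overline B)$, and that

$$\sum_k\langle k\rangle^s\|Q_kf\|_\infty\le C|f|_{s+4}.\tag{2.3}$$

Let $V=H^1_\sigma(B)$, with $\|w\|_V=\|\nabla w\|$. Let $W$ be its completion in the norm $\|w\|_W=\|\partial_3w\|$. Integration along vertical chords gives $\|w\|\le C\|w\|_W$. Define $V_n$ as the $V$-orthogonal complement of $V\cap\mathcal P_{n-1}^3$ in $V\cap\mathcal P_n^3$.

**Lemma 2.2.** *(1) Let $f\in\mathcal P_n^3$, $h\in\mathcal P_{n+1}$ and $\int h=0$. Then the solution of*
$$-\Delta w+\nabla\sigma=f,\quad\operatorname{div}w=h,\quad w|_{\partial B}=0,\quad\textstyle\int\sigma=0\tag{2.4}$$
*consists of polynomials of degree at most $n+2$.*

*(2) The space $V_n$ is $L^2$-orthogonal to $\mathcal P^3_{n-3}$, and $\|w\|\le C\langle n\rangle^{-1}\|w\|_V$ on $V_n$.*

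*(3) Both $V$ and $W$ are the orthogonal sum of the spaces $V_n$.*

*Proof.* Let $\mathcal P^0_{n+1}$ be the mean-zero part of $\mathcal P_{n+1}$. The operator in (2.4) maps $(1-|y|^2)\mathcal P_n^3\times\mathcal P^0_{n+1}$ injectively into $\mathcal P_n^3\times\mathcal P^0_{n+1}$. These spaces have the same dimension, which proves (1).

Let $\phi\in V_n$ and $f\in\mathcal P^3_{n-3}$, and solve (2.4) with $h=0$. Then $w\in V\cap\mathcal P^3_{n-1}$, so
$$\int f\cdot\phi=\int\nabla w:\nabla\phi=0.$$
Jackson's inequality now gives the bound in (2).

By the same identity, a field orthogonal in $V$ to every $V_n$ is $L^2$-orthogonal to all polynomials, and so it vanishes. Finally, let $u\in V_{n'}$ and $\phi\in V_n$ with $n'<n$. By (2),
$$\int\partial_3u\cdot\partial_3\phi=-\int\partial_3^2u\cdot\phi=0.$$
This proves (3). ∎

A *form* will be an expression

$$\mathfrak m(u,\phi)=\sum_{|\alpha|,|\alpha'|\le1}\int\gamma_{ij}^{\alpha\alpha'}\,\partial^\alpha u_i\,\overline{\partial^{\alpha'}\phi_j}\,dy$$

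with smooth coefficients. It is *vertical* if no derivative other than $\partial_3$ occurs. We write $|\mathfrak m|_s$ for the sum of the norms $|\gamma|_s$ of its coefficients.

For $R\ge1$ and $w=\sum w_n$ with $w_n\in V_n$, define

$$\mathcal Nw=\sum_n\theta_nw_n,\qquad\theta_n=\min\{\langle n\rangle,R\}.$$

The truncation makes $\mathcal N$ bounded on $V$ and on $W$. All constants below are independent of $R$.

**Lemma 2.3.** *For every integer $s\ge1$,*
$$
|\mathfrak m(u,\mathcal N^s\phi)-\mathfrak m(\mathcal N^su,\phi)|\le C_s\big(|\mathfrak m|_6\|\mathcal N^{s-1}u\|_V+|\mathfrak m|_{s+5}\|u\|_V\big)\|\phi\|_V.\tag{2.5}
$$
*If $\mathfrak m$ is vertical, (2.5) also holds with $W$ in place of $V$. If $\mathfrak m$ contains no derivatives, the right side of (2.5) bounds $|\mathfrak m(u,\mathcal N^s\phi)|$ itself.*

*Proof.* Let $\mathfrak m_k$ be the form with coefficients $Q_k\gamma$. Integrating by parts and using Lemma 2.2(2), we find
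$$\mathfrak m_k(u_n,\phi_{n'})=0\quad\text{if }|n-n'|\ge k+3.$$
For the other indices,
$$|\theta_{n'}^s-\theta_n^s|\le C_s\big(\langle k\rangle\theta_n^{s-1}+\langle k\rangle^s\big),$$
$$|\mathfrak m_k(u_n,\phi_{n'})|\le C\|Q_k\gamma\|_\infty\|u_n\|_V\|\phi_{n'}\|_V.$$
Apply the Cauchy–Schwarz inequality on each of the $2k+5$ diagonals, and sum over $k$ using (2.3). This gives (2.5).

For a vertical form, the last bound holds with $W$-norms, and the decomposition is also orthogonal in $W$. For a form without derivatives, use instead
$$\theta_{n'}^s\|\phi_{n'}\|\le C_s\big(\theta_n^{s-1}+\langle k\rangle^{s-1}\big)\|\phi_{n'}\|_V.\qquad∎$$

**Lemma 2.4.** *Let $\mathfrak a,\mathfrak b$ be Hermitian forms, with $\mathfrak b$ vertical, such that*
$$\mathfrak a(w,w)\ge c_0\|w\|_V^2,\qquad\mathfrak b(w,w)\ge c_0\|w\|_W^2.\tag{2.6}$$
*Put $\Gamma_s=1+|\mathfrak a|_s+|\mathfrak b|_s$. Below, $C_s$ depends on $s,c_0,\Gamma_6$, whereas $C_0$ depends only on $c_0$.*

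*(1) For smooth $F$, the solution $w\in W$ of $\mathfrak b(w,\phi)=\int F\cdot\bar\phi$, $\phi\in W$, is a smooth element of $V$, and*
$$|w|_s\le C_s\big(|F|_{s+2}+\Gamma_{s+6}\|F\|\big).$$

*(2) Let $\tau\in\mathbb R\setminus\{0\}$, $u\in V$ and $\ell\in V'$. If $i\tau\mathfrak a(u,\cdot)+\mathfrak b(u,\cdot)=i\tau\ell$, then*
$$\|\mathcal N^su\|_V\le C_0\|\ell\circ\mathcal N^s\|_{V'}+C_s\Gamma_{s+5}\|\ell\|_{V'}.$$

*Proof.* Put $\mathfrak p=i\tau\mathfrak a+\mathfrak b$ and $\|w\|_\tau^2=|\tau|\|w\|_V^2+\|w\|_W^2$, allowing $\tau=0$. Then $|\mathfrak p(w,w)|\ge\frac{c_0}{2}\|w\|_\tau^2$.

Apply Lemma 2.3 with $\phi=\mathcal N^sw$, in $V$ for $\mathfrak a$ and in $W$ for $\mathfrak b$. Absorb the term of order $s-1$ by interpolation. We obtain

$$\|\mathcal N^sw\|_\tau^2\le C_0|\mathfrak p(w,\mathcal N^{2s}w)|+C_s\Gamma_{s+5}^2\|w\|_\tau^2.\tag{2.7}$$

In case (2),
$$|\mathfrak p(u,\mathcal N^{2s}u)|\le|\tau|^{1/2}\|\ell\circ\mathcal N^s\|_{V'}\|\mathcal N^su\|_\tau,\qquad\|u\|_\tau\le C_0|\tau|^{1/2}\|\ell\|_{V'}.$$
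The claim follows from (2.7).

In case (1), $w$ exists by the Lax–Milgram theorem. Lemma 2.2(2) gives
$$\Big|\int F\cdot\mathcal N^s\bar\phi\,\Big|\le\sum_n\langle n\rangle^s\operatorname{dist}_{L^2}(F,\mathcal P^3_{n-3})\|\phi_n\|\le C_s|F|_{s+1}\|\phi\|_W.$$
Use (2.7) with $\tau=0$ and with $s+1$ in place of $s$, and let $R\to\infty$. This bounds $\sum_n\langle n\rangle^s\|w_n\|$, and hence $|w|_s$. The series $\sum w_n$ converges in $C^\infty$, so $w\in V$. ∎

### 2.3. Tame estimates for the linearized problem

We follow the terminology of Hamilton [9]. A map between graded Fréchet spaces is *tame* if it is continuous and locally satisfies $|P(u)|_s\le C_s(1+|u|_{s+s_0})$, with $s_0$ independent of $s$.

Grade $\mathcal H=\bigcap_kH^k(\mathbb R\times B)$ by

$$\|f\|_s^2=\sum_n\int(\langle n\rangle+|\tau|)^{2s}\|Q_n\hat f(\tau)\|^2\,d\tau,$$

where the hat is the Fourier transform in $t$. Let $\mathcal Z=\{f\in\mathcal H:tf\in\mathcal H\}$, with norms $\|f\|_s+\|tf\|_s$. A subscript $+$ denotes the functions vanishing for $t\le0$. We need three facts.

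**(a)** A continuous linear operator on $\mathcal E$ that maps $\mathcal P_n$ into $\mathcal P_{n+c}$, for a fixed $c$, is tame on $\mathcal E$, $\mathcal H$ and $\mathcal Z$. Indeed, by Markov's inequality its $L^2$-norm on $\mathcal P_n$ is at most a fixed power of $\langle n\rangle$. This applies to derivatives and to the solution operator of (2.4). By the same dimension count, it applies to the inverse Dirichlet Laplacian $\Delta_D^{-1}$.

**(b)** Degrees and time frequencies add under multiplication. Hence
$$\|f_1\cdots f_k\|_s\le k^sC^k\sum_i\|f_i\|_{s+5}\prod_{j\ne i}\|f_j\|_5,$$
and likewise when factors lie in $\mathcal E$. So products are tame in $\mathcal E\oplus\mathcal Z$. By the geometric series, $f\mapsto1/f$ is tame near any fixed nowhere vanishing element of $\mathcal E$.

**(c)** Dyadic decomposition in $\langle n\rangle$, or in $\langle n\rangle+|\tau|$, shows that $\mathcal E$ and $\mathcal H$ are tame spaces in the sense of [9]. Seeley's extension operator in $t$ [18] makes $\mathcal H_+$ a tame direct summand of $\mathcal H$. Multiplication by $(1+t^2)^{1/2}$ identifies $\mathcal Z,\mathcal Z_+$ with $\mathcal H,\mathcal H_+$. The conditions of zero spatial mean and of zero boundary value define tame direct summands, the latter through the projection $\Delta_D^{-1}\Delta$.

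We consider the linearized problem

$$D\mathcal F(X,q)(Y,\varpi)=(f,h),\qquad Y|_{\partial B}=0,\qquad\int_B\varpi=\int_Bh=0.\tag{2.8}$$

In the *static case*, all functions belong to $\mathcal E$. In the *dynamic case*, $(X,q)$ belongs to $\mathcal E\oplus\mathcal Z$, and $Y,\varpi,f,h$ belong to $\mathcal Z_+$.

**Proposition 2.1.** *In both cases, (2.8) is uniquely solvable for all $(r,\nu,\kappa,X,q)$ in a fixed neighbourhood of the reference state. The solution is a tame function of $(r,\nu,\kappa,X,q,f,h)$. In the dynamic case, $t^k(f,h)\in\mathcal H$ implies $t^k(Y,\varpi)\in\mathcal H$ for each integer $k\ge1$.*

*Proof.* **Step 1: reduction to $V$.** Put $G=A\nabla q/\det\nabla X$ and $H_{kl}=A_{ki}\partial_iG_l$. In the local coordinates $x=X(y)$, $G$ is the gradient of $q$, and $H$ is its Hessian multiplied by $\det\nabla X$. In particular $H$ is symmetric. Differentiating the cofactor matrix gives

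$$D(A\nabla q)(Y,\varpi)=A\nabla(\varpi-Y\cdot G)+HY+\operatorname{div}(A^{\rm T}Y)\,G.\tag{2.9}$$

With $\sigma=\varpi-Y\cdot G$, problem (2.8) therefore reads
$$\mathcal LY+A\nabla\sigma=f-hG,\qquad\operatorname{div}(A^{\rm T}Y)=h,$$
where
$$\mathcal LY=rY_{tt}-\partial_j(\nu A_{kj}A_{kl}\partial_lY_t)-\partial_3(\kappa\partial_3Y)+HY-\partial_j\big(\nu\,D(A_{kj}A_{kl})[Y]\,\partial_lX_t\big).$$

Let $T=A^{-\rm T}$, and let $w^h$ be the velocity in (2.4) with data $(0,h)$. Write $Y=T(w+w^h)$ and test with $T\phi$, $\phi\in V$. With primes denoting time derivatives, we get

$$
\mathfrak c(t;w'',\phi)+\mathfrak a(w',\phi)+\mathfrak b(w,\phi)+\mathfrak d_1(t;w',\phi)+\mathfrak d_0(t;w,\phi)=\int F\cdot\phi.\tag{2.10}
$$

Here $w(t)\in V$, $F=T^{\rm T}(f-hG-\mathcal L(Tw^h))$, and $\mathfrak c(t;w,\phi)=\int r\,Tw\cdot T\phi$. The forms

$$\mathfrak a(w,\phi)=\int\nu A_{kj}A_{kl}\,\partial_l(Tw)\cdot\partial_j(T\phi),$$
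$$\mathfrak b(w,\phi)=\int\kappa\,\partial_3(Tw)\cdot\partial_3(T\phi)+HTw\cdot T\phi$$

are evaluated at the time-independent part of $(X,q)$. The coefficients of $\mathfrak d_0$, $\mathfrak d_1$ and $\partial_t\mathfrak c$ lie in $\mathcal Z$ and vanish at the reference state. By (a) and (b), $F$ and all the coefficients depend tamely on the data.

At the reference state, $\xi=(Tw)\circ\bar\Psi^{-1}$ belongs to $H^1_\sigma(\Omega)$. There $\mathfrak a(w,w)=\mu\|\nabla\xi\|^2$, and

$$\mathfrak b(w,w)=\lambda m^2\|\omega\cdot\nabla\xi\|^2-g\int\bar\rho'\xi_3^2\ge\lambda(m^2-m_{\rm c}^2)\|\omega\cdot\nabla\xi\|^2\ge c\|w\|_W^2.$$

The form $\mathfrak b$ is vertical for all values of the parameters. Hence (2.6) persists in a neighbourhood of the reference state.

Once (2.10) is solved, $F-T^{\rm T}\mathcal L(Tw)$ is a gradient $\nabla\sigma$. We recover $\sigma$ tamely from (2.4), and adjust it by a function of $t$ to normalize $\varpi$. The static case now follows from Lemma 2.4(1).

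For the dynamic case, first let $F\in\mathcal H_+$. Shrink the neighbourhood so that the coefficients of $\mathfrak d_1$, $t\mathfrak d_0$ and $\partial_t\mathfrak c$ are bounded pointwise by a small $\epsilon$. The choice of $\epsilon$ will not depend on the order of the estimates.

Let $\Theta_s$ be $1+\|F\|_s$ plus the norms of order $s$ of all coefficients. Tameness is a local property, so constants may depend on $\Theta_{s_0}$ for one fixed $s_0$. Log-convexity gives
$$\Theta_{i+5}\Theta_{j+5}\le C\Theta_{i+j+5}.$$

**Step 2: time derivatives.** We solve (2.10) by Galerkin's method, with $w=0$ for $t\le0$. Put $E_j=\|\partial_t^{j+1}w\|_{L^2_tV}$, at first on a finite interval $(0,t_1)$.

Test with $w'$ and use Hardy's inequality $\|w/t\|_{L^2_tV}\le2E_0$. The terms containing $\partial_t\mathfrak c$, $\mathfrak d_1$ and $\mathfrak d_0$ are at most $C\epsilon E_0^2$. Thus $E_0\le C\|F\|_0$. This estimate also proves uniqueness.

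Next differentiate (2.10) $j$ times and test with $\partial_t^{j+1}w$. The top-order term from $\mathfrak d_1$ is absorbed as before. The top-order term from $\partial_t\mathfrak c$ is handled by Gronwall's inequality, because $\mathcal Z\subset L^1_tL^\infty$. Hardy's inequality handles $(\partial_t^j\mathfrak d_0)(t;w,\cdot)$. By induction,

$$E_j\le C_j\Big(\|F\|_j+\sum_{i=1}^j\Theta_{i+5}E_{j-i}\Big)\le C_j\Theta_{j+5}.\tag{2.11}$$

These bounds are independent of $t_1$ and pass to the Galerkin limit.

**Step 3: spatial regularity of $u=w'$.** Write (2.10) as $\mathfrak a(u,\cdot)+\mathfrak b(w,\cdot)=\ell(t)$. By Step 2, $\ell\in L^2_tV'$. Differentiation in $t$ and the Fourier transform give
$$i\tau\mathfrak a(\hat u,\cdot)+\mathfrak b(\hat u,\cdot)=i\tau\hat\ell.$$

Apply Lemma 2.3 to $\mathfrak d_1$, to $t\mathfrak d_0$, and to the derivative-free form $\mathfrak c$. Together with Hardy's inequality for $\mathcal N^sw$, this gives

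$$\|\ell\circ\mathcal N^s\|_{L^2_tV'}\le C\epsilon\|\mathcal N^su\|_{L^2_tV}+C_s\big(\|\mathcal N^{s-1}(u,u')\|_{L^2_tV}+\Theta_{s+6}\big),$$

where $C$ is independent of $s$. For any $\epsilon'>0$, Young's inequality gives
$$\theta_n^{s-1}(1+|\tau|)\le\epsilon'\theta_n^s+C_{s,\epsilon'}(1+|\tau|)^s.$$
Lemma 2.4(2) and (2.11) therefore yield
$$\|\mathcal N^su\|_{L^2_tV}\le C_s\Theta_{s+6}.$$
Letting $R\to\infty$ and using (2.11) again, we obtain tame bounds for $u$ in $\mathcal H$.

**Step 4: decay.** By Hardy's inequality, $w/t$ has tame bounds in $L^2(\mathbb R;|\cdot|_s)$. Hence (2.10) can be written as
$$\mathfrak b(w(t),\phi)=\int\tilde F(t)\cdot\phi,$$
where $\tilde F$ is built from $F$, $u$, $u'$ and $w/t$, and has tame bounds in the same spaces. Apply Lemma 2.4(1) at each time. With (2.11), this gives $w\in\mathcal H_+$ with tame bounds.

The function $tw$ solves (2.10) with source $tF$ plus terms that are linear in $w$, $w'$ and their spatial derivatives. If $F\in\mathcal Z_+$, this source lies in $\mathcal H_+$. By uniqueness, $tw\in\mathcal H_+$, again with tame bounds. Induction treats $t^kw$.

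Finally, subtracting the equations for two values of the parameters and applying these estimates proves continuity. ∎

### 2.4. Existence and decay of nonlinear solutions

We use the Nash–Moser theorem in the following form [9, Theorems II.3.1.1 and III.1.1.1]. Let $P$ be a smooth tame map on an open subset of a tame space, with values in a tame space. Suppose that $DP(u)$ is invertible for every $u$, and that $(u,f)\mapsto DP(u)^{-1}f$ is tame. Then $P$ has smooth local inverses.

For $\pi=(r,\nu,\kappa,X^0,q^0)$ and $U=(Y,\varpi)$ as in (2.8), put

$$\mathcal G(\pi,U)=\mathcal F\big((X^0,q^0)+U\big)-\mathcal F(X^0,q^0).$$

This polynomial map is smooth and tame. Its second component has zero mean, because $\int\det\nabla X$ depends only on $X|_{\partial B}$.

By Proposition 2.1, the theorem applies to $(\pi,U)\mapsto(\pi,\mathcal G(\pi,U))$ in both the static and the dynamic case. Thus, for $\pi$ near the reference state, the equation $\mathcal G(\pi,U)=G_0$ has a unique small solution for each small $G_0$. This solution depends continuously on $(\pi,G_0)$.

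**The limiting equilibrium.** In the static case take $(X^0,q^0)=(\Psi,\bar p\circ\Psi)$ and $G_0=-\mathcal F(X^0,q^0)$. We obtain a smooth static zero $(X^\infty,q^\infty)$ of $\mathcal F$ near the reference state.

A map that is $C^1$-close to $\bar\Psi$ and equals $\Psi$ on $\partial B$ is a diffeomorphism onto $\overline\Omega$. Hence $\Phi=X^\infty\circ\Psi^{-1}$ is a deformation, and $\Phi_*(\rho^0,M^0)$ is an equilibrium. Local uniqueness gives the last assertion of Theorem 1.1(1).

**The global solution.** The fields $v_j$ in (1.3) and the corresponding normalized pressures are determined by successive Neumann problems. They therefore depend continuously on the data. They determine the formal Taylor coefficients $(X_j,q_j)$ of $(X,q)$ at $t=0$, with $X_0=\Psi$. Compatibility gives $X_j|_{\partial B}=0$ for $j\ge1$.

Choose $\chi\in C_c^\infty(-2,2)$ equal to $1$ near $0$, and form the Borel sum

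$$(X^0,q^0)=(1-\chi(t))(X^\infty,q^\infty)+\sum_{j\ge0}\chi(t/\delta_j)\frac{t^j}{j!}(X_j,q_j).$$

Given $K$, take $\delta_j=1$ for $j\le K$, and choose the other $\delta_j$ so that the series converges smoothly and its tail is as small as we wish in $C^K$. For sufficiently small data, $(X^0,q^0)$ then lies in any prescribed neighbourhood of the reference state.

The residual $\mathcal F(X^0,q^0)$ vanishes to infinite order at $t=0$ and is zero for $t\ge2$. Its second component has zero mean. So $G_0=-1_{t\ge0}\,\mathcal F(X^0,q^0)$ is small in $\mathcal Z_+$. The dynamic case gives a small $U\in\mathcal Z_+$ with
$$\mathcal F\big((X^0,q^0)+U\big)=0\qquad\text{for }t\ge0.$$

Through (2.1), this is a global smooth solution of (1.1) with the given data, and it satisfies (1.4). Uniqueness follows from the $L^2$ energy estimate for the difference of two smooth solutions. No boundary terms occur, since both velocities vanish on $\partial\Omega$.

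For $t\ge2$, the function $D\mathcal F(X^\infty,q^\infty)U$ is a sum of terms that are at least quadratic in $U$. If $t^jU\in\mathcal H$, Proposition 2.1 therefore gives $t^{2j}U\in\mathcal H$. Starting from $j=1$, we obtain (1.5). This proves Theorem 1.1(1). ∎

### 2.5. Construction of unstable solutions

Now let $m<m_{\rm c}$, and let $\Omega$ be any smooth bounded domain. As in [10, 11], consider for $z>0$ the minimum

$$\alpha(z)=\min\Big\{z^2+z\mu\|\nabla w\|^2+\lambda\|\bar M\cdot\nabla w\|^2-g\!\int\!\bar\rho'w_3^2\ :\ w\in H^1_\sigma,\ \int\!\bar\rho|w|^2=1\Big\}.$$

It is continuous and strictly increasing, negative for small $z$, and positive for large $z$. Let $\Lambda$ be its zero and $\tilde u$ a minimizer at $z=\Lambda$. By elliptic regularity $\tilde u$ is smooth. Moreover $\bar\rho'\tilde u_3\ne0$, and then $(\tilde u_1,\tilde u_2)\ne0$ by incompressibility.

We seek a power series in $e^{\Lambda t}$, as in the parameterization method [4]. Use labels in $\Omega$, with
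$$X=x+\eta,\quad u=\eta_t,\quad\rho\circ X=\bar\rho,\quad M\circ X=\bar M\cdot\nabla X,\quad q=\bar p+\eta\cdot\nabla\bar p+\sigma.$$
By (2.9), the equations are

$$
\begin{cases}\bar\rho u_t-\mu\Delta u-\lambda(\bar M\cdot\nabla)^2\eta-g\bar\rho'\eta_3e_3+\nabla\sigma=f,\\
\operatorname{div}u=\operatorname{div}Z,\qquad u|_{\partial\Omega}=0.\end{cases}\tag{2.12}
$$

Here $Z=(I-A^{\rm T})u$, so $\operatorname{div}Z=(I-A):\nabla u$. After substituting $\operatorname{div}\eta=\int_{-\infty}^t\operatorname{div}Z$, every term of $f$ is at least quadratic. These terms involve derivatives of order at most two of $\eta$ and $u$, and of order at most one of $\sigma$.

Let $\mathfrak A^k$ be the space of series $\sum_{j\ge1}e^{j\Lambda t}f_j$, with norm $\sum_j(\|f_j\|_{H^k}+j^{k/2}\|f_j\|)$. It is a Banach algebra for $k\ge2$. The gradient maps it to $\mathfrak A^{k-1}$, and integration from $-\infty$ is bounded on it.

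For $z=j\Lambda$ with $j\ge2$, the identity $\alpha(\Lambda)=0$ shows that the form governing $u_j$ in (2.12) is at least $\frac12(z\int\bar\rho|w|^2+\mu\|\nabla w\|^2)$ on $H^1_\sigma$. Bogovskii's operator gives a field in $H_0^1$ with divergence $\operatorname{div}Z_j$, with $L^2$-norm at most $C\|Z_j\|$, and with $H^1$-norm at most $C\|\operatorname{div}Z_j\|$ [8, Section III.3]. Hence the linear problem for $(u_j,\sigma_j)$, with $\int\sigma_j=0$, is uniquely solvable, and

$$\|u_j\|\le C\big(j^{-1}\|f_j\|+\|Z_j\|+j^{-1/2}\|\operatorname{div}Z_j\|\big),$$
$$\|u_j\|_{H^k}+\|\sigma_j\|_{H^{k-1}}\le C\big(\|f_j\|_{H^{k-2}}+\|\operatorname{div}Z_j\|_{H^{k-1}}+j\|u_j\|_{H^{k-2}}\big).$$

By interpolation and the equation, the part of $(u,\sigma)$ with $j\ge2$ is bounded in $\mathfrak A^k\times\mathfrak A^{k-1}$ by

$$C\Big(\|f\|_{\mathfrak A^{k-2}}+\|\operatorname{div}Z\|_{\mathfrak A^{k-1}}+\sum_jj^{k/2}\|Z_j\|\Big).$$

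For $k\ge4$, the nonlinear terms are bounded multilinear maps into these norms. For the last norm we use $\eta_j=u_j/(j\Lambda)$. The contraction principle gives, for small $\epsilon$, a solution
$$u=\epsilon e^{\Lambda t}\tilde u+O(\epsilon^2)\quad\text{in }\mathfrak A^k.$$

Its coefficients are $\epsilon^j$ times smooth fields that are determined recursively and do not depend on $k$ or $\epsilon$. Fix a small $\epsilon$ for $k=6$. The resulting classical solution on $(-\infty,0]$ is then $O(e^{\Lambda t})$ in every $H^k$ as $t\to-\infty$.

At $t=0$ we have
$$v\circ X=\epsilon\tilde u+O(\epsilon^2),\qquad(\rho-\bar\rho)\circ X=-\epsilon\bar\rho'\tilde u_3/\Lambda+O(\epsilon^2).$$
This proves Theorem 1.1(2). ∎

### 2.6. Construction of initial data

We prove Proposition 1.1. The idea of correcting data through Stokes problems is taken from [15].

Consider the polynomial map $\mathcal C^K=(\mathcal C_0,\dots,\mathcal C_K)$ of the variables $(v_0,\dots,v_{K+1})$:

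$$\mathcal C^K:\ \mathcal X_K:=\prod_{j\le K}H_\sigma^{2(K-j)+2}\times L^2_\sigma\ \longrightarrow\ \prod_{j\le K}\big(H^{2(K-j)}\cap L^2_\sigma\big).$$

We have $\mathcal C_j=\mathbb P(\rho^0v_{j+1}-\mu\Delta v_j+R_j)$, where $R_j$ depends on $v_0,\dots,v_j$. Give $\nabla^av_i$ the weight $a+2i$. Each monomial of $R_j$ has total weight at most $2j+1$, so $R_j$ takes values in $H^{2(K-j)+1}$.

Consequently the derivative of $\mathcal C^K$ in $(v_0,\dots,v_K)$ is a triangular isomorphism plus a compact operator. Its range is closed and has finite codimension. Also, by Stokes regularity, a zero of $\mathcal C^K$ with smooth $v_{K+1}$ is smooth.

We claim that $D\mathcal C^K$ is onto at every smooth point. If so, by density it remains onto when the variation of $v_{K+1}$ is restricted to a suitable finite-dimensional subspace of $C_c^\infty\cap L^2_\sigma$.

For $K=0$ the claim holds because $\mathbb P\rho^0$ is invertible on $L^2_\sigma$. Assume it for $K-1$. Solve the first $K$ linearized equations with a variation of $v_K$ in $C_c^\infty$. Stokes regularity gives the two additional derivatives required in $\mathcal X_K$. Then solve the last equation for the variation of $v_{K+1}$. This proves the claim.

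Now start from a smooth zero of $\mathcal C^K$. Perturb $(\rho^0,M^0)$ slightly, or replace $v_{K+1}$ by an $L^2$-close element of $C_c^\infty\cap L^2_\sigma$. The implicit function theorem gives a nearby zero with $v_{K+1}\in C^\infty_c$. This zero is smooth, and solving for $v_{K+2}$ extends it to a smooth zero of $\mathcal C^{K+1}$.

Apply this first at the equilibrium, with $2K\ge l$, to reach the given $(\rho^0,M^0)$. Then keep $(\rho^0,M^0)$ fixed and repeat for $K+1,K+2,\dots$, with summable and sufficiently small corrections in $\mathcal X_K$. Each $v_j$ converges in $C^\infty$, and the limit is compatible. ∎

## 3. Loss of smoothness in non-convex domains

This section proves Theorem 1.2. We compare the limits of two solutions whose initial fields differ in a thin layer around the grazing field lines. If both limits were regular, the response on these lines would be much smaller than the force acting on them.

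### 3.1. Grazing directions

A non-convex smooth domain has a tangent direction of strictly concave normal curvature. Such directions form an open subset of the three-dimensional unit tangent bundle of $\partial\Omega$.

Map this bundle to the four-dimensional manifold of oriented lines. The map has rank three wherever the normal curvature is nonzero. At any point $(x,e)$ of rank three, the range of its derivative consists of the variations of the line whose displacement at $x$ is tangent to $\partial\Omega$. These hyperplanes are different for different points $x$ of one line.

Hence two regular sheets corresponding to different tangency points meet transversally. The images of points of lower rank have zero three-dimensional measure, by the area formula. Therefore almost every concavely tangent line has no other tangency, and its direction is grazing. The set of grazing directions is open by the implicit function theorem.

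Fix a grazing direction, with its segment and its tangency point $P$. Near $P$, the boundary points at which $\omega$ is tangent form a smooth curve $\Gamma(y_1)$, transversal to $\omega$, with $\Gamma(0)=P$. Let $e$ be the inward normal at $P$.

Let $O\subset\Omega$ be a small ball centred at a point of the segment, to be chosen in Section 3.3. For $M^0=\bar M+N$ with $N\in\mathcal D(O)$ small in $C^8$, let $\varphi_s$ be the flow of $M^0$ on $\mathbb R^3$. Put
$$\Psi(y)=\varphi_{y_3}\big(\Gamma(y_1)+y_2e\big).$$
For a small fixed $r_0$, this chart maps

$$\mathcal U=\{|y_1|<r_0,\ \ 0<y_2<r_0,\ \ z_-(y_1,y_2)<y_3<z_+(y_1,y_2)\}$$

into $\Omega$, where $z_\pm$ are the smooth transversal exit times. Let $\Sigma$ be the face $y_2=0$ of $\mathcal U$. Each field line of $\Sigma$ meets $\partial\Omega$ at three points, namely $y_3=z_-,0,z_+$.

The Jacobian $J=\det\nabla\Psi$ is independent of $y_3$. We orient $\Gamma$ so that $J>0$.

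### 3.2. Limiting equilibria and error estimates

Let $\mathcal S_K$ be the set of small $N\in\mathcal D(O)$ for which some global smooth solution satisfies (1.7), with the second upper limit less than $K$. It suffices to prove that each $\mathcal S_K$ is nowhere dense. Constants may depend on $K$, but the required smallness of $\varepsilon$ and $N$ will not.

Take $N\in\mathcal S_K$ and such a solution. The energy identity

$$\frac d{dt}\int\Big(\frac{\rho|v|^2}2+\frac{\lambda|M|^2}2+g\rho x_3\Big)dx=-\mu\|\nabla v\|^2$$

gives $\nabla v\in L^2_tL^2$. Choose $t_j\to\infty$ such that $(\rho,M)(t_j)$ converges in $C^7$. Since $\|\partial_t(\rho,M)\|\le C\|\nabla v\|$ for large $t$, the convergence is uniform in $L^2$ on $[t_j,t_j+1]$. Testing the momentum equation on these intervals shows that the limit is an equilibrium.

From now on $(\rho,M,p)$ denotes this limit, with $\int p=\int\bar p$. It is bounded in $C^7$ and is $O(\varepsilon)$-close to $(\bar\rho,\bar M,\bar p)$ in $C^2$. We extend the differences beyond $\Omega$ by a fixed extension operator.

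Every field line of $M^0$ reaches $\partial\Omega$ in bounded time. The fluid flow at time $t$ carries it to the field line of $M(t)$ with the same starting point and the same parameter. Hence the flow maps at the times $t_j$ converge uniformly to a continuous measure-preserving map $\Phi$ that fixes $\partial\Omega$. With $\mathsf D=M^0\cdot\nabla$, understood as differentiation along field lines,

$$\rho\circ\Phi=\bar\rho,\qquad\mathsf D\Phi=M\circ\Phi,\qquad\lambda\mathsf D^2\Phi=\nabla p(\Phi)+g\bar\rho e_3.\tag{3.1}$$

Near $O$ and on $\Psi(\overline{\mathcal U})$, we can integrate the second equation from a transversal end. On these sets $\Phi$ is therefore bounded in $C^7$, is $C^1$-close to the identity, and has Jacobian one.

The same statements hold on these sets for the map $\Phi'$ associated with any other $N'\in\mathcal S_K$. Indeed, both initial fields equal $\bar M$ near $P$, so their lines coincide there.

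Below, primes refer to $N'$, except in $\bar\rho'$. Set
$$Y=\Phi'-\Phi,\qquad\sigma=p'-p,\qquad f=\lambda(\mathsf D'^2-\mathsf D^2)\Phi',\qquad\mathcal Q=\|f\|+\|N'-N\|.$$
The function $f$ is supported in $O$, where $\Phi'$ is regular.

**Lemma 3.1.** *With $d=\operatorname{dist}(\cdot,\partial\Omega)$,*
$$\|Y\|+\|\mathsf DY\|+\|\sigma\|+\|d\,\nabla\sigma\|\le C\mathcal Q.\tag{3.2}$$

*Proof.* By (3.1),
$$-\lambda\mathsf D^2Y+\nabla p'(\Phi')-\nabla p(\Phi)=f.\tag{3.3}$$

We treat the pressure as Brenier does in [3]. Since $\Phi$ and $\Phi'$ preserve measure, $\int p(\Phi')=\int p(\Phi)$, and the same holds for $p'$. Taylor's formula then gives

$$\Big|\int\big(\nabla p'(\Phi')-\nabla p(\Phi)\big)\cdot Y\Big|\le\big(g\|\bar\rho'\|_\infty+O(\varepsilon)\big)\|Y\|^2.$$

Integrating $\mathsf D\big((x\cdot\omega-c)|Y|^2\big)$ over $\Omega$, with a suitable constant $c$, gives
$$\inf(M^0\cdot\omega)\,\|Y\|\le L\|\mathsf DY\|.$$
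Test (3.3) with $Y$. By (1.6), we get $\|Y\|+\|\mathsf DY\|\le C\|f\|$.

Put $b=M'-M$ and $\varrho=\rho'-\rho$. Composing these functions with $\Phi'$ and using (3.1), we find $\|b\|+\|\varrho\|\le C\mathcal Q$. The equilibrium equations give

$$\nabla\sigma=\lambda(M'\cdot\nabla b+b\cdot\nabla M)-g\varrho e_3,$$
$$\Delta\sigma=\operatorname{div}\big(\lambda\,b\cdot\nabla(M+M')-g\varrho e_3\big).$$

The first identity yields $\|\sigma\|\le C\|\nabla\sigma\|_{H^{-1}}\le C\mathcal Q$. Testing the second with $d^2\sigma$ completes the proof. ∎

### 3.3. An estimate on the grazing surface

Put $X=\Phi\circ\Psi$ and $T=J^{-1}\nabla X$. On $\mathcal U$ write $Y\circ\Psi=Tw$ and $S=\sigma\circ X$, and regard $f$ as a function of $y$. Interpolation between (3.2) and the $C^7$ bounds gives

$$\|Y\circ\Psi\|_{C^2(\mathcal U)}+\|\sigma\|_{C^2}\le C\mathcal Q^{10/17}.\tag{3.4}$$

Suppose $\mathcal Q\le1$. Then the quadratic terms in (3.3) and in the volume constraint are $O(\mathcal Q)$ pointwise. Thus, uniformly on $\overline{\mathcal U}$,

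$$\mathsf Lw+\nabla S=(\nabla X)^{\rm T}f+O(\mathcal Q),\qquad\operatorname{div}w=O(\mathcal Q),\tag{3.5}$$

where
$$\mathsf Lw=JT^{\rm T}\big(-\lambda\partial_3^2(Tw)+\nabla^2p(X)\,Tw\big).$$
This is a symmetric ordinary differential operator in $y_3$. By (1.6), it is positive on $H^1_0(z_-,z_+)$.

Fix $\chi\in C_c^\infty(-r_0,r_0)$ with $\chi(0)=1$. By positivity, there is a unique continuous field $\psi=(\psi_1,0,\psi_3)$ on $\Sigma$ such that

$$(\mathsf L\psi)_1=(\mathsf L\psi)_3=0\ \text{ for }y_3\ne0,\qquad\psi|_{y_3=z_\pm}=0,\qquad[\partial_3\psi]_{y_3=0}=\chi(y_1)e_1.$$

Here the brackets denote the jump. The field $\psi$ is $C^3$ on each side of $y_3=0$. Its divergence $\partial_1\psi_1+\partial_3\psi_3$ is Lipschitz across $y_3=0$, because $\partial_3\psi_3$ has no jump.

Define
$$\Upsilon=\partial_1\partial_3X\cdot T\psi-\partial_1X\cdot\partial_3(T\psi).$$
This function has the jump $-\chi|\partial_1X|^2/J$ at $y_3=0$. For the unperturbed equilibrium it is therefore nonzero at some point $y^*=(0,0,y_3^*)$ with $y_3^*\in(z_-,z_+)\setminus\{0\}$.

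We take the corresponding point of the segment as the centre of $O$. The differential system for $\psi$ depends continuously on $J$, $T$, $\partial_3T$, $\nabla^2p(X)$ and $z_\pm$. For small $\varepsilon$ and $N$ we thus have

$$\Upsilon(y^*)\ne0,\qquad\Psi(y^*)\in\operatorname{int}O.\tag{3.6}$$

**Lemma 3.2.** *For small $\mathcal Q>0$,*
$$\Big|\int_\Sigma Jf\cdot T\psi\,dy_1dy_3\Big|\le C\mathcal Q|\log\mathcal Q|.$$

*Proof.* On $\Sigma$, the field $w$ vanishes at $y_3=z_\pm$ and also at $y_3=0$. The jump of $\partial_3\psi$ therefore contributes nothing to Green's formula. Multiplying (3.5) by $\psi$, we get

$$\int_\Sigma Jf\cdot T\psi=\int_\Sigma w_2(\mathsf L\psi)_2-\int_\Sigma S\operatorname{div}\psi+O(\mathcal Q).$$

Let $\theta(y_2)$ be a cutoff with small fixed support and $\theta(0)=1$.

*The first integral.* Extend $w$ by zero beyond the ends $z_\pm$. Extend $k_0=(\mathsf L\psi)_2$ beyond these ends as a piecewise $C^1$ function of $(y_1,y_3)$. Then
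$$\int_\Sigma k_0w_2=-\int_{\mathcal U}\partial_2(\theta k_0w_2).$$
Substitute $\partial_2w_2=-\partial_1w_1-\partial_3w_3+O(\mathcal Q)$ and integrate by parts in $y_1$. By (3.2), the result is $O(\mathcal Q)$.

*The second integral near the tangency.* Split $\operatorname{div}\psi=k_1+k_2$, where $k_1$ is Lipschitz and supported near $y_3=0$, and $k_2$ vanishes near $y_3=0$. Then
$$\int_\Sigma k_1S=-\int_{\mathcal U}\partial_2(\theta k_1S).$$
Substitute $\partial_2S$ from (3.5), and integrate the term $(\mathsf Lw)_2$ by parts once in $y_3$. The result is again $O(\mathcal Q)$.

*The second integral away from the tangency.* On the support of $k_2$, the function $d\circ X$ is comparable to the distance from the ends. Consider the part of $\Sigma$ where this distance is about $2^{-j}$. Apply the $L^1$ trace inequality in an adjacent region of $\mathcal U$ whose widths in $y_2$ and $y_3$ are about $2^{-j}$. This bounds the integral of $|S|$ over that part by
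$$C\big(\|\sigma\|+\|d\,\nabla\sigma\|\big)\le C\mathcal Q.$$
There are $O(|\log\mathcal Q|)$ such parts with $2^{-j}\ge\mathcal Q$. The remaining part has area $O(\mathcal Q)$, and $S$ is bounded. ∎

### 3.4. Proof of Theorem 1.2

Suppose that $\mathcal S_K$ is dense in a nonempty open set, and fix $N\in\mathcal S_K$ in that set. By (3.6), there is a smooth $\vartheta(y_1,y_3)$, supported near $y^*$, with $\int_\Sigma\vartheta\Upsilon\ne0$.

Choose $\zeta\in C_c^\infty(\mathbb R)$ with $\zeta(0)=0$ and $\zeta'(0)=1$. For small $h>0$, let $N_h$ be the vector field whose components in the chart $\Psi$ are

$$J^{-1}\big(\zeta'(y_2/h)\,\vartheta,\ -h\,\zeta(y_2/h)\,\partial_1\vartheta,\ 0\big).$$

It belongs to $\mathcal D(O)$. With $\delta=\exp(-h^{-1/4})$, we have $\delta N_h\to0$ in $C^\infty$ as $h\to0$. By density, there is $N'\in\mathcal S_K$ such that
$$\|N'-N-\delta N_h\|_{C^8}\le\delta^2.$$

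The fields $N_h$ and $\mathsf DN_h$ are uniformly bounded and are supported in a layer of width $O(h)$. Hence $\mathcal Q\le C\delta h^{1/2}$, and Lemma 3.2 gives

$$\delta^{-1}\Big|\int_\Sigma Jf\cdot T\psi\Big|\le Ch^{1/4}\longrightarrow0.$$

On the other hand, (3.4) shows that on $\Sigma$

$$\delta^{-1}Jf\longrightarrow\lambda\big(\partial_3(\vartheta\,\partial_1X)+\vartheta\,\partial_1\partial_3X\big)$$

uniformly. After an integration by parts,

$$\delta^{-1}\int_\Sigma Jf\cdot T\psi\longrightarrow\lambda\int_\Sigma\vartheta\Upsilon\ne0.$$

This is a contradiction. Each $\mathcal S_K$ is therefore nowhere dense, and we take $\mathcal R$ to be the complement of $\bigcup_{K\in\mathbb N}\mathcal S_K$ in the chosen neighbourhood of $0$. ∎
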